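\documentclass[aps,pra,preprint]{revtex4}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\re}{\mathrm{Re}\,}

\begin{document}
\title{Proof of a Bose glass phase for hard spheres in deep bichromatic optical lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a continuous gas of bosonic hard spheres in a deep, incommensurate bichromatic lattice has a Bose glass phase at zero temperature. With one particle per well, the gas is a Mott insulator while the depth $W$ of the second lattice is below the two-atom energy $U$. It is a Bose glass for all but a small measure of depths in an interval above $U$. With half a particle per well, it is a Bose glass for every $0<W<2U$. In the glass, the superfluid fraction of a ring of $q$ wells is at most $\exp(-q^\alpha)$, for any prescribed $\alpha<1$. The compressibility is finite and positive, and we obtain its deep-lattice limit in closed form. No Bose-Hubbard, mean-field or Tonks-Girardeau approximation is made. The required depth of the primary lattice is independent of the system size, but is not computed.
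\end{abstract}

\maketitle

\section{Introduction}

Atoms held in a tube and exposed to two standing waves of wavelengths $\lambda_1$ and $\lambda_2$ move in a quasiperiodic potential \cite{fallani}. We take $\lambda_1/2$ as the unit of length and set $\hbar=2m=1$. The Hamiltonian is then
\begin{equation}\label{H}
H=\sum_{i=1}^N\Big[-\nabla_i^2+\tfrac14\omega_\perp^2r_{\perp i}^2+V\sin^2\pi z_i+W\sin^2\pi(\beta z_i+\theta)\Big]+\sum_{i<j}v(r_{ij}).
\end{equation}
Here $\beta=\lambda_1/\lambda_2$, the lattice depths are $V=s_1E_{R_1}$ and $W=s_2E_{R_2}$, and $v$ is a three-dimensional hard core of diameter $0<a<1/2$. From each bracket we subtract its lowest eigenvalue at $W=0$. Three ground states are expected \cite{fisher}: a superfluid, a gapped Mott insulator, and a Bose glass, which is insulating but compressible.

Gordillo, Carbonell-Coronado and De Soto \cite{gordillo} studied Eq.~(\ref{H}) by diffusion Monte Carlo, with $\beta=7/9$ and up to 90 wells. They reported a Bose glass at one particle and at half a particle per well. In the first case they found that it gives way to a superfluid as $W$ grows, even in their deepest lattices. Phase diagrams have also been computed for the Bose-Hubbard model \cite{roux,roscilde,deng} and for the Lieb-Liniger gas in shallow bichromatic potentials \cite{yao}. All of them rest on simulations of finite systems.

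Proofs have been confined to other models. Mott phases are established for lattice bosons \cite{ffu}. Absence of superfluidity in a random potential is known in the Gross-Pitaevskii limit \cite{kmsy}, and in the Tonks-Girardeau limit \cite{sw}, which maps to free fermions. Recent mathematical work on many-body localization concerns disordered spin chains \cite{dhh}. The closest results are those of Mastropietro \cite{m15,m22}. For weakly interacting spinless lattice fermions in a strong quasiperiodic potential, he proved exponential decay of ground-state correlations and a vanishing Drude weight. His expansion relies on fermionic cancellations, and his theorem does not address the compressibility.

In this work we prove both defining properties of a Bose glass for Eq.~(\ref{H}) itself, at the two densities of Ref.~\cite{gordillo}. The depth $V$ is large but fixed as the system grows. To our knowledge, this is the first such proof for a continuous interacting Bose gas away from the two limits just mentioned.

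We assume that $\|k\beta\|\ge c/k^2$ for some $c>0$ and all integers $k\neq0$, where $\|\cdot\|$ is the distance to the nearest integer. This holds for almost every $\beta$, and for the golden mean. The thermodynamic limit is taken on rings of $q$ wells, with $\beta$ replaced by its continued-fraction convergents $p/q$ with $q$ odd. There are infinitely many of these. For $0<|k|<q$ we have $\|k\beta\|\le\|kp/q\|+1/q\le2\|kp/q\|$. Hence, for any small enough $\gamma>0$,
\begin{equation}\label{dio}
\|kp/q\|\ge8\gamma/k^2\qquad(0<|k|<q).
\end{equation}

\section{Method}

Let $E(N)$ be the ground-state energy of $N$ atoms, and $\Omega(\mu)=\min_N[E(N)-\mu N]$. We use two auxiliary parameters. A field $h_j$ acts on the atoms with $|z-j|<1/2$. A twist gives a factor $e^{\pm i\phi}$ to each crossing of the plane $z=1/2$, which we call the seam. Both vanish unless stated otherwise.

We write the partition function as a sum over space-time contours, in the spirit of Refs.~\cite{bku,yarotsky}, and coarse-grain it repeatedly, as was done for classical contour models in Refs.~\cite{gkk,bk}. The obstacle is that some wells can gain or lose an atom at arbitrarily small cost. However, such wells are far apart, and a contour that meets only one of them cannot change its occupation. Shifting $\mu$ to keep these wells at Diophantine positions is an idea we take from Refs.~\cite{m15,m22}.

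\subsection{Isolated wells}

Let $\mathcal E_N$ be the ground-state energy of $N$ hard disks in the transverse trap, without the zero-point energy. Then $\mathcal E_0=\mathcal E_1=0$, and we define
\begin{equation}
U=\mathcal E_2>0,\qquad U_3=\inf_{N\ge3}\frac{\mathcal E_N-U}{N-2},\qquad W_*=2U_3-U .
\end{equation}
The Hubbard form $\mathcal E_N=UN(N-1)/2$ would give $W_*=3U$.

We only need $U_3>U$, which follows from the Hall-Post argument \cite{hp}. The $N$ oscillators equal a center-of-mass oscillator plus $2/N$ times the sum of the relative oscillators of all pairs. Each of the latter is at least $U$, so $\mathcal E_N\ge(N-1)U$. Equality would require a wave function $\Psi_1(\mathbf r_1-\mathbf r_2)\Psi_2(\mathbf r_1+\mathbf r_2,\mathbf r_3,\dots)$, with $\Psi_1>0$ outside a disk of radius $a$. For $N\ge3$ this is impossible, because atom 3 excludes a disk of radius $2a$ in the variable $\mathbf r_1-\mathbf r_2$. Finally, packing gives $\mathcal E_N\ge cN^2-CN$, so the infimum is attained. Thus $U_3>U$ and $W_*>U$.

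Well $j$ has phase $\theta_j=\theta+jp/q$. By the \emph{isolated well} $j$ we mean the hard-disk system with an extra energy $W\sin^2\pi\theta_j-\mu+h_j$ per atom.

\subsection{From the continuum to a space-time lattice}

Consider a periodic array of cells with $L$ columns and $M$ rows. Each row lasts an imaginary time $t$. A column $i$ is either \emph{frozen}, with one integer label $\sigma$, or \emph{live}, with two consecutive labels. Labels count atoms. They have complex energies $u_i(\sigma)$, and we put $u_i^-=\min_\sigma\re u_i(\sigma)$.

A configuration is a set of active cells, together with a label on each inactive cell. Vertically adjacent inactive cells have equal labels. A \emph{column model of strength $A$} is a sum over configurations
\begin{equation}\label{model}
Z=\sum\ \prod_{\text{inactive}}e^{-u_i(\sigma)}\prod_Xw(X),\qquad
|w(X)|\le\prod_{\text{cells of }X}e^{-A-u_i^-},
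\end{equation}
where $X$ runs over the connected components of the active set. The weight $w(X)$ may depend on the labels at the two ends of each maximal vertical segment of $X$. It is invariant under time translations, and independent of $M$ if $X$ misses a row.

For a function $G$ of position and time, let $[G\sigma]$ be the sum over those segments of $G\sigma$ at the upper end minus $G\sigma$ at the lower end. Conservation of atoms is expressed by three conditions. The first two are part of the definition.
\begin{itemize}
\item[(C1)] $w(X)=0$ unless $[\sigma]=0$.
\item[(C2)] $u_i(\sigma)+t\mu\sigma$ is independent of $\mu$. If $X$ misses a row, $w(X)$ depends on $\mu$ only through the factor $\exp[\mu\tau\sigma]$, where $\tau$ is the time counted from that row.
\item[(C3)] $u_i$ is independent of $\phi$. If $X$ misses a column, $w(X)$ depends on $\phi$ only through the factor $\exp[i\phi G\sigma]$. Here $G=1$ from the seam to that column and $G=0$ elsewhere.
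\end{itemize}
The brackets telescope, so these conditions survive when components and inactive cells are glued into larger sets.

\begin{lemma}\label{start}
Fix $\delta_0>0$ and a large $A_0$, and put $t_0=A_0/\delta_0$. Let $\theta,\mu,W,h_j$ be complex and bounded, and $|\phi|\le1$. Give each well one label, or two consecutive labels, from $\{0,1,2\}$. Suppose that, apart from the ground states with these occupations, all levels of the isolated well lie at least $2\delta_0$ above the lowest, in real part. Then, for $V$ large independently of $q$ and for all large $M$, $\mathrm{Tr}\,e^{-Mt_0(H-\mu N)}$ is a column model of strength $A_0$ with $L=q$. It is analytic in the parameters, obeys (C3), and has
\begin{equation}\label{u0}
u_j(\sigma)=t_0\big\{\mathcal E_\sigma+\sigma(W\sin^2\pi\theta_j-\mu+h_j)\big\}.
\end{equation}
\end{lemma}

\emph{Proof.} Constants in this proof may depend on $t_0$, but not on $V$ or $q$.

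\emph{One atom.} Call the intervals $|z-j|<1/4$ cores, and the intervals between them barriers. Let $H_z\ge0$ be the longitudinal operator at $W=0$, with ground state $\psi>0$. Let $H_D$ be its Dirichlet restriction to the cores, with ground state $\chi$ and energy $E_D$ in each core.

As $V\to\infty$, the weight of $\psi^2$ farther than $1/8$ from the minima is $O(V^{-1/2})$. Cutting $\psi$ off therefore shows that $E_D\to0$. The second eigenvalue of $H_z$ and of $H_D$ diverges, uniformly in the quasimomentum, by the harmonic approximation \cite{simon}. At each quasimomentum both semigroups thus approach the projector on $\chi$, and $\|e^{-t_0H_z}-e^{-t_0H_D}\|\to0$.

For a path of duration $t_0$, let $J=0$ if it visits no barrier. Otherwise let $J-1$ be its number of passages from one barrier to a different one. Let $P_k$ be the Feynman-Kac kernel of $e^{-t_0H_z}$ restricted to $J\ge k$. We have just shown that $\|P_1\|\to0$.

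Now consider the diffusion generated by $-\psi^{-1}H_z\psi$. Its Dirichlet eigenfunction $\chi/\psi$ is even and satisfies $(\psi^2(\chi/\psi)')'\le0$, so it is largest at the center of the core. A path starting there therefore stays in the core with probability at least $e^{-t_0E_D}$. Every passage crosses a center. The strong Markov property and Schur's test then give $\|P_k\|\le(t_0E_D)^{k-1}$. Consequently, for any fixed $Y\ge1$, the kernel weighted by $Y^J$ has norm at most 2 when $V$ is large.

\emph{Several wells.} Sort the paths of $e^{-t_0(H-\mu N)}$ by the set of barriers that some atom visits. Atoms cannot interact across an unvisited barrier, since $a<1/2$. Each term is thus a tensor product, in Fock space, of number-conserving operators $T_I$, one for each group $I$ of wells joined by visited barriers.

At most $C|I|(1+R^2)$ spheres fit in $I$ within distance $R$ of the axis. Hence $N$ atoms confined to $I$ have energy at least $cN^2/|I|-CN$. If $|I|\ge2$, at least $|I|/2$ barriers are visited. The number of visited barriers and the net number of seam crossings are both at most the sum of $J$ over the atoms.

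By the Cauchy-Schwarz inequality, the kernel of $T_I$ is then bounded by $C^NY^{-|I|/2}$ times the geometric mean of two positive kernels. One is the hard-sphere kernel confined to $I$. The other is the noninteracting kernel with weight $(eY)^{2J}$ for each atom. It follows that
\begin{equation}\label{TI}
\|T_I\|\le\sup_NC^NY^{-|I|/2}e^{-cN^2/|I|}\le(C'/\sqrt Y)^{|I|}\qquad(|I|\ge2),
\end{equation}
where $Y$ is as large as we wish. The same domination shows that every $T_I$ is Hilbert-Schmidt.

\emph{One well.} Take $N$ atoms in one core, first with $W=0$. Multiplying $\chi^{\otimes N}$ by hard-disk eigenfunctions gives admissible trial states. Conversely, any sequence of states of bounded energy approaches $\chi^{\otimes N}$ times a transverse function as $V\to\infty$. These functions have bounded oscillator energy, so a subsequence converges. Since $\chi^2$ concentrates at a point, the limit vanishes where two disks overlap.

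By the min-max principle, the eigenvalues and eigenspaces converge to those of the disks, and the semigroup converges in norm. By Duhamel's formula and the concentration of $\chi^2$, the second lattice can be replaced by its value at $z=j$. Large $N$ is controlled by the bound $C^Ne^{-cN^2}$. We obtain
\[
T_{\{j\}}=\sum_{\text{labels}}e^{-u_j(\sigma)}\Pi_\sigma+T_j',\qquad\|T_j'\|\le2e^{-2A_0-u_j^-},
\]
where the $\Pi_\sigma$ are mutually orthogonal projectors of rank one.

\emph{The trace.} Insert these decompositions in each of the $M$ rows, and call a cell inactive if it carries some $\Pi_\sigma$. The trace factorizes over the components $X$. Each $w(X)$ is a sum of at most $2^{|X|}$ terms, one for each choice of visited barriers. If $X$ misses a row, a term is bounded by a product of operator norms. Otherwise we use Hilbert-Schmidt norms in two rows. This costs a factor independent of $M$, which is below $2^{|X|}$ for large $M$. This proves Eq.~(\ref{model}). Conditions (C1)--(C3) hold because each $T_I$ conserves the number of atoms. $\square$

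\subsection{Changing the scale}

Let $K$ be a large multiple of $5\times10^4$, $\Lambda=K/(5\times10^4)$ and $B=4K^2\Lambda$. Starting at the seam, group the columns into blocks of between $K$ and $2K-1$ columns. If $L<2K$, use a single block. A coarse cell is one block times $B$ rows. We always take $M$ divisible by the required power of $B$. For a live column put $g_i=u_i(\sigma+1)-u_i(\sigma)$.

\begin{lemma}\label{step}
Let $A$ be large, depending on $K$. Suppose that the live columns are more than $2K$ apart. Suppose that each is either \emph{kept}, with $|\re g_i|\le A/10$, or \emph{dropped}, with $|\re g_i|\ge A/100$. Then $Z$ equals a column model of strength $\Lambda A$ on the coarse cells, with
\begin{equation}\label{unew}
u'_I\Big(\sum_{i\in I}\sigma_i\Big)=B\sum_{i\in I}\{u_i(\sigma_i)-f_i(\sigma_i)\},\qquad|f_i|\le e^{-A/600}.
\end{equation}
A dropped column retains only its label of lower energy. The $f_i$ are independent of $\mu$. Analyticity is preserved, and so is (C3) if $L\ge2K$.
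\end{lemma}

\emph{Proof.} We omit the factors $e^{-u_i^-}$ from all bounds, and put $b=A/300$.

\emph{Contours.} First declare active all cells of dropped columns that carry the label of higher energy. Next, take each resulting component that has fewer than $K$ cells and meets a kept column. Declare active the cells of that column between the lowest and the highest one in the component. This filling at most doubles its size.

Call the components $\Gamma$ of the enlarged set contours. Sum over the original configurations that produce them. This sum factorizes over the contours, and
\[
|w(\Gamma)|\le6^{|\Gamma|}e^{-A|\Gamma|/200}\le e^{-b|\Gamma|}.
\]

Call a connected set small if it has fewer than $K$ cells, and large otherwise. A small contour that meets a kept column meets no other live column. It therefore obeys the better bound $3^{|\Gamma|}e^{-A|\Gamma|/2}$. Because of the filling, each of its original components meets the kept column within a single vertical segment of the contour. By (C1), the labels at the two ends of that segment agree.

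We can thus extend the labels through all small contours. This defines a background that changes only at large contours. Dividing the weight of a small contour by the background weight of its cells costs at most $e^{A|\Gamma|/10}$, and nothing if it meets no kept column. The relative weight is therefore at most $e^{-b|\Gamma|}$. It is independent of $\mu$ by (C2), and of $\phi$ by (C3) if $L\ge2K$.

\emph{Summing the small contours.} Fix the large contours and the background. The small contours form a gas of connected sets that may not overlap or touch. We use the Koteck\'y-Preiss theorem \cite{kp} in the following form. For weights at most $e^{-b|\Gamma|}$ with $b$ large, the partition function of such a gas is $\exp\sum_S\Phi(S)$. The sum is over connected sets $S$, called clusters. The term $\Phi(S)$ depends analytically on the weights of the contours inside $S$ only, and $|\Phi(S)|\le e^{-(b-c)|S|}$ with an absolute constant $c$. Here only clusters that do not touch a large contour appear.

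For small $S$, share $\Phi(S)$ equally among its cells in a kept column, or among all its cells if it meets no kept column. Every cell receives at most $e^{-b/2}$ in modulus. A cell farther than $K$ from the large contours receives an amount that depends only on its column and its own label. This amount is $f_i(\sigma)$. For large $S$, write $e^{\Phi(S)}=1+(e^{\Phi(S)}-1)$ and expand the product.

\emph{The new weights.} Each term now contains a family of large sets $Q$, which are contours or clusters. Declare a coarse cell active if it lies within distance $K$ of one of them. An inactive coarse cell has exactly the weight $e^{-u'}$. All other factors and constraints involve a single component $X'$ of active coarse cells. Summing them defines $w'(X')$, and the conservation conditions follow by telescoping.

A walk of $2|Q|$ steps covers $Q$. Cut it into at most $3|Q|/K$ pieces of at most $K$ steps. The $K$-neighborhood of a piece meets at most 25 coarse cells. The family in $X'$ therefore has $\sum|Q|\ge K|X'|/75$, and extracting $e^{-b|Q|/2}$ from each member yields $e^{-bK|X'|/150}$.

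There are at most $2^{|X'|+\sum|Q|}$ backgrounds in $X'$. For large $A$, the remaining sum over families, including the factors $2^{|Q|}$, is at most $e^{|X'|}$. The shares and the change from $u^-$ to $u'^-$ cost another $e^{|X'|}$. The new strength is at least $bK/150-3\ge\Lambda A$. $\square$

Energies can be read off once a single column is left.

\begin{lemma}\label{end}
Suppose that these steps lead to $L=1$, at real parameters. For each label with $\re u(\sigma)\le u^-+A/2$,
\[
t\{E(\sigma)-\mu\sigma\}=\re\{u(\sigma)+v_\sigma\},\qquad|v_\sigma|\le e^{-A/4}.
\]
The function $v_\sigma$ is analytic, with the same bound, wherever the model and this condition on $\sigma$ persist. Every ground state of $H-\mu N$ has $N$ equal to such a label.
\end{lemma}

\emph{Proof.} By (C1), all inactive cells have the same label. Hence $Z=\sum_\sigma Z_\sigma$, plus a fully active term of modulus at most $e^{-M(A+u^-)}$. By (C2), $Z_\sigma\propto e^{Mt\mu\sigma}$, and an imaginary shift of $\mu$ does not affect the hypotheses of Lemma~\ref{step}. Fourier analysis in $\mathrm{Im}\,\mu$ identifies $Z_\sigma$ with the trace over $N=\sigma$, up to the fully active term. That term also bounds the trace over any other sector.

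For the stated labels, $e^{Mu(\sigma)}Z_\sigma$ is a gas of intervals with weights at most $e^{-A|X|/2}$. Its cluster expansion gives $v_\sigma$ as $M\to\infty$. Any other label has $|Z_\sigma|\le(2e^{-A/2-u^-})^M$. $\square$

\subsection{Tuning the parameters}

Take reference values $(\mu_0,W_0)$ in a compact set on which $0<\mu_0<\min(W_0,U_3)$ and $\mu_0\ne U$. Adding an atom to an isolated well of phase $\vartheta$ that holds $\ell=0$ or $1$ atoms costs
\[
e_\ell(\vartheta)=\ell U+W_0\sin^2\pi\vartheta-\mu_0 .
\]
The function $e_0$ has two simple zeros $\pm y_0$. If $\mu_0>U$, then $e_1$ has two simple zeros $\pm y_1$. We call these the Fermi phases, with $0<y_\ell<1/2$. We write $e$ for whichever of $e_0,e_1$ is smaller in modulus.

The isolated wells hold $N_*(\theta)$ atoms, where $N_*$ counts the pairs $(j,\ell)$ with $e_\ell(\theta_j)<0$. The $\theta_j$ are equally spaced modulo 1, so $|N_*-nq|\le2$ with $n=2\sum_\ell y_\ell$. We assume that any two Fermi phases $y,y'$, equal or not, satisfy
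\begin{equation}\label{sep}
\|y-y'-kp/q\|\ge\gamma/k^2\qquad(0<|k|<q/2).
\end{equation}

From now on $C$ denotes constants that depend only on the compact set. We choose, in this order, a small $r$, a large $K$, a small $\delta_0$, a large $A_0$ and a large $V$. The letter $\eta$ denotes quantities that vanish as $A_0\to\infty$, uniformly in $q$, $\theta$ and the scale.

After $k$ steps the strength is $A_k=\Lambda^kA_0$ and a row lasts $t_k=B^kt_0$. We define
\[
\delta_k=A_k/t_k=\delta_0(2K)^{-2k},\qquad R_k=\{j:|e(\theta_j)|\le\delta_{k-1}/20\},
\]
where $\delta_{-1}=4K^2\delta_0$. The live columns at level $k$ will be those that contain a well of $R_k$. At level 0, every other well gets its occupation of lowest reference energy.

A well of $R_k$ is within $C\delta_{k-1}$ of a Fermi phase. By Eq.~(\ref{sep}), two such wells are at least $(\gamma/C\delta_0)^{1/2}(2K)^{k-1}$ apart. A column contains at most $(2K)^k$ wells. The spacing required in Lemma~\ref{step} therefore holds at every level if $\delta_0$ is small.

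For $j\in R_k$, let $\Delta_j^{(k)}=g/t_k$ be the addition energy of its column, and let $\xi_j^{(k)}=\Delta_j^{(k)}-e(\theta_j)-h_j$ be the mismatch.

Suppose that $|\xi^{(i)}|\le\delta_i/100$ for all $i<k$ at some real point with $h=0$. Keep the sets $R_i$ and the labels of that point, and let $(\theta,\mu,W,h)$ vary over complex values, with the maximum norm. Lemma~\ref{start} applies within distance $r\delta_{-1}$. Step $i$ is allowed within distance $r\delta_i$, because there $\Delta^{(i)}$ moves by less than $\delta_i/50$. This follows by induction from Eqs.~(\ref{u0}) and (\ref{unew}), Cauchy's estimate, and
\begin{equation}\label{sum}
\sum_{i\ge0}\frac{e^{-A_i/600}}{t_i\delta_i^2}\le\eta .
\end{equation}
The level-$k$ model thus exists within distance $r\delta_{k-1}$. We call the neighborhood of half that radius its \emph{window}. Equation~(\ref{sum}) gives two further facts.
\begin{itemize}
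\item[(a)] In the window, the corrections $f/t_i$ from all steps $i<k$ have first and second derivatives at most $\eta$ in each $\Delta_j^{(k)}$, and at most $q\eta$ in the total energy.
\item[(b)] Allowed steps $i\ge k$ change an addition energy by at most $\eta\delta_k^2$, and the total energy by at most $q\eta\delta_k^2$.
\end{itemize}

The numbers $\Delta_j^{(k)}$ depend on the arbitrary positions of the blocks. To compare different wells we relate them to true energies. Take a real point of the window at which $|\Delta^{(k)}_j|\le\delta_k/10$ for one well $j$, and $|\Delta^{(k)}_i|\ge\delta_k/2$ for all other $i\in R_k$. Then
\begin{equation}\label{probe}
E(N+1)-E(N)-\mu=\Delta_j^{(k)}+O(\eta\delta_k).
\end{equation}
Here $N$ is the smaller label of the column of $j$, plus the labels of lowest energy of all other columns.

To see this, drop the other columns and keep $j$ until $L=1$. Before each step, shift $\mu$ so that the current $\Delta_j$ vanishes. The $f_i$ do not depend on $\mu$, and by (b) the shifts made after step $i$ add up to at most $\eta\delta_i$. All earlier steps thus remain allowed, and Lemma~\ref{end} gives Eq.~(\ref{probe}).

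\begin{lemma}\label{tune}
There is a real pair $(\mu,W)$ within $\eta$ of $(\mu_0,W_0)$ at which $|\xi_j^{(k)}|\le\eta\delta_k$ for all real $\theta$, all $k$ and all $j\in R_k$. If $\mu_0<U$, we can take $W=W_0$.
\end{lemma}

\emph{Proof.} Fix an $\eta$ valid in the preceding bounds, and put $\zeta=\sqrt\eta$. We construct pairs $(\mu_k,W_k)$ at which $|\xi^{(k)}|\le\zeta\delta_k$ for all $\theta$, such that pair $k+1$ is within $C\zeta\delta_k$ of pair $k$. The reference pair has $\xi^{(0)}=0$. Suppose that pair $k$ has been reached. Then $|W_k-W_0|\le C\zeta\delta_0$, and (a) gives $|\xi^{(i)}|\le C\zeta\delta_i$ for all $i\le k$. In particular, step $k$ is allowed.

Consider an auxiliary ring in which one well has $\theta_j=\pm y_\ell$ exactly, and all others feel the field $h_i=\delta_k\,\mathrm{sgn}\,e(\theta_i)$. For this ring put
\[
D_\ell=E(N_*+1)-E(N_*)-\mu_k .
\]
By translation and reflection of the ring, $D_\ell$ depends neither on $j$ nor on the sign.

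Now take any $\theta$ and any $j\in R_{k+1}$. A shift of $\theta$ by at most $C\delta_k$, together with the fields $h_i$, produces such an auxiliary ring. For large $K$ it lies in the window. By (a), the mismatches change by at most $C(\eta+\zeta\delta_0)\delta_k$. Thus $\Delta_j^{(k)}$ is small, and every other $\Delta_i^{(k)}$ has the sign of $h_i$ and modulus above $\delta_k/2$. No frozen well crosses a Fermi phase. Equation~(\ref{probe}) applies with $N=N_*$, and with (b) it gives
\[
|\xi_j^{(k+1)}-D_\ell|\le C(\eta+\zeta\delta_0)\delta_k,\qquad|D_\ell|\le2\zeta\delta_k .
\]

We cancel $D_\ell$ by changes that solve $\delta\mu-\delta W\sin^2\pi y_\ell=D_\ell$. If $\mu_0<U$ there is one equation, and we take $\delta W=0$. Otherwise there are two, which are solvable because $\sin^2\pi y_0-\sin^2\pi y_1=U/W_0$. The changes are at most $C\zeta\delta_k$. By (a), the new mismatch is at most $C(\eta+\zeta\delta_0)\delta_k$. This is below $\zeta\delta_{k+1}$ for small $\delta_0$ and large $A_0$.

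The pairs converge, and their limit has $|\xi^{(k)}|\le C\zeta\delta_k$ for every $k$. We rename $C\zeta$ as $\eta$. $\square$

\section{Results}

\subsection{One particle per well}

The superfluid fraction is the response to the twist \cite{fbj}, which is what the winding-number estimator measures. The compressibility $\partial n/\partial\mu$ at resolution $\nu$ is a second difference of $\Omega$:
\begin{equation}\label{defs}
\frac{\rho_s}{\rho}=\frac{q^2}{2N}\,\frac{\partial^2E(N)}{\partial\phi^2}\Big|_{\phi=0},\qquad
\kappa_\nu=\frac{2\Omega(\mu)-\Omega(\mu+\nu)-\Omega(\mu-\nu)}{q\nu^2}.
\end{equation}

Fix $a$, $\omega_\perp$, $\beta$, an exponent $0<\alpha<1$ and a small $\varepsilon>0$. Both theorems below assert that there are positive constants $V_0$, $q_0$ and $\nu_0$, depending only on these data, for which their conclusions hold whenever $V\ge V_0$ and $q\ge q_0$.

We say that the ring is a \emph{Bose glass of density $n$ and compressibility $\kappa$} if there is a $\mu$ with the following property. For every $\theta$ and every ground state of $H-\mu N$,
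\begin{equation}\label{BG}
|N-nq|\le3,\qquad\rho_s/\rho\le e^{-q^\alpha},\qquad|\kappa_\nu-\kappa|\le\varepsilon\quad\text{for }q^{-1/2}\le\nu\le\nu_0 .
\end{equation}
The last bound implies that any thermodynamic limit of $\Omega/q$ has neither a kink nor a straight segment at $\mu$. In particular, there is no charge gap.

\begin{theorem}\label{one}
(i) For $0\le W<U-\varepsilon$, the system with $N=q$ is a Mott insulator. It has $\rho_s/\rho\le e^{-q^\alpha}$ and
\[
E(q+1)+E(q-1)-2E(q)\ge U-W-\varepsilon .
\]
(ii) For all $W\in(U,W_*)$ outside a set of measure at most $\varepsilon$, the ring is a Bose glass of density $1$ and compressibility
\[
\kappa=\frac{4}{\pi\sqrt{W^2-U^2}} .
\]
\end{theorem}

The exceptional set may depend on $V$ and $q$. At fixed $V$, Fatou's lemma shows that all $W$ outside a set of measure $\varepsilon$ satisfy (ii) along an infinite sequence of rings.

We first prove Eq.~(\ref{BG}) at any pair $(\mu,W)$ given by Lemma~\ref{tune}. There all steps are allowed, and each dropped well retains its reference occupation. At most one well is live when $L=1$. Lemma~\ref{end} then gives $|N-N_*|\le1$, which is the first bound.

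\emph{Compressibility.} Choose $k$ with $r\delta_k/4<\nu\le r\delta_{k-1}/4$, and let $\mu'$ be $\mu$ or $\mu\pm\nu$. Let $F(\mu',h)$ be the sum of $u/t_k$ over the columns at level $k$, with the labels that minimize it at $h=0$. Taking absolute values in Eq.~(\ref{model}) gives
\[
Z\le2^L(1+2e^{-A_k})^{LM}e^{-Mt_kF(\mu',0)} .
\]
Hence $\Omega(\mu')\ge F(\mu',0)-q\eta\delta_k^2$.

For the opposite bound, put $h_j=\pm\delta_k$ on $R_k$, with the sign of $\Delta_j^{(k)}$ at $\mu'$. With the fields $h$ or $2h$, every live column can be dropped at once, and all later steps are allowed. By (b) and Lemma~\ref{end}, $\Omega=F+O(q\eta\delta_k^2)$ at both points. Since $\Omega$ is concave in the fields, (a) gives
\[
\Omega(\mu')\le2\Omega(\mu',h)-\Omega(\mu',2h)=F(\mu',0)+O(q\eta\delta_k^2).
\]

By (C2), $F(\mu',0)$ is a linear function of $\mu'$ plus $\sum_{j\in R_k}\min(0,\Delta_j^{(k)}+\mu-\mu')$, with $\Delta_j^{(k)}$ evaluated at $\mu$. Since $\delta_k<4\nu/r$, we obtain
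\[
\kappa_\nu=\frac1{q\nu^2}\sum_{j\in R_k}\max\big(0,\nu-|\Delta_j^{(k)}|\big)+O(\eta).
\]
Lemma~\ref{tune} replaces $\Delta_j^{(k)}$ by $e(\theta_j)$ with an error $\eta\nu$, and $R_k$ contains all wells with $|e(\theta_j)|\le2\nu$. What remains is a Riemann sum of spacing $1/q$, for a function of total variation at most $8\nu$. Therefore
\begin{equation}\label{kappa}
\kappa_\nu=\sum_\ell\frac{2}{\pi W_0\sin2\pi y_\ell}+O\Big(\eta+\nu+\frac1{q\nu}\Big).
\end{equation}

\emph{Superfluid fraction.} Let $k$ be the first level with $L=1$. All steps before the last have $L\ge2K$, so the energies $u$ below level $k$ are independent of $\phi$. All $k$ steps are thus allowed for complex $|\phi|\le1$.

By Eq.~(\ref{unew}) and Lemma~\ref{end}, $E(N)$ is a constant plus the real part of an analytic function of $\phi$ of modulus at most $3Ke^{-A_{k-1}/600}$. Since $q\le(2K)^k$, we have
\[
A_{k-1}\ge A_0q^{\alpha'}/\Lambda,\qquad\alpha'=\ln\Lambda/\ln2K .
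\]
We choose $K$ so large that $\alpha'>\alpha$. Cauchy's estimate then gives $\rho_s/\rho\le e^{-q^\alpha}$ for large $q$. This completes the proof of Eq.~(\ref{BG}).

\emph{Proof of (i).} For $W+\varepsilon/2\le\mu\le U-\varepsilon/2$, every isolated well holds one atom and has a gap bounded below. We start with no live columns, so every step is allowed. Lemma~\ref{end} gives $N=q$ throughout this range of $\mu$, which is the bound on the gap. The bound on $\rho_s/\rho$ follows as above. $\square$

\emph{Proof of (ii).} Density 1 corresponds to
\[
y_1=y,\qquad y_0=\tfrac12-y,\qquad W_0=\frac U{\cos2\pi y},\qquad\mu_0=\frac{W_0+U}2 .
\]
We restrict $W_0$ to $[U+\varepsilon/4,W_*-\varepsilon/4]$, where $U<\mu_0<\min(W_0,U_3)$. We also require $\|4y-kp/q\|\ge8\gamma/k^2$ for $0<|k|<q$. This removes a set of $W_0$ of measure at most $C\gamma$, which we make smaller than $\varepsilon/4$.

Twice the difference of two Fermi phases is $0$ or $\pm4y$ modulo 1. Equation~(\ref{sep}) thus follows from this requirement, Eq.~(\ref{dio}) and $\|x\|\ge\|2x\|/2$. Each remaining $y$ gives a Bose glass at a tuned pair $(\mu,W)$, and Eq.~(\ref{kappa}) gives the stated $\kappa$. It remains to show that the tuning loses little measure.

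Let $x_\ell=\ell U+W\sin^2\pi y_\ell-\mu$, so that $|x_\ell|\le\eta$. Take two values $y,y'$, and let $d$ be the largest of $|y-y'|$, $|\mu-\mu'|$ and $|W-W'|$. We claim that
\begin{equation}\label{lip}
|x_\ell-x_\ell'|\le\eta d .
\end{equation}
This is immediate if $d>r\delta_0$. Otherwise choose $k$ with $r\delta_{k+1}<d\le r\delta_k$. Consider the level-$k$ auxiliary ring of Lemma~\ref{tune} for the primed data, with $\theta=y'_\ell$. It lies in the windows of both $(y_\ell,\mu,W)$ and $(y'_\ell,\mu',W')$. For small $r$, Eq.~(\ref{probe}) applies in both, with the same $N$. The first gives $D_\ell=x'_\ell-x_\ell+O(\eta\delta_k)$, and the second gives $D_\ell=O(\eta\delta_k)$. This proves Eq.~(\ref{lip}).

Finally,
\[
W=W_0+\frac{x_0-x_1}{\cos2\pi y},\qquad\mu=W\cos^2\pi y-x_0 .
\]
With Eq.~(\ref{lip}), these identities give first $d\le C|y-y'|$, and then $|W-W'|\ge(1-\eta)|W_0-W_0'|$. The map $W_0\mapsto W$ thus moves points by at most $\eta$, and retains at least a fraction $1-\eta$ of the measure. Its image misses a measure at most $\varepsilon$ of $(U,W_*)$. $\square$

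\subsection{Half a particle per well}

At this density no depths have to be excluded.

\begin{theorem}\label{half}
For every $W\in[\varepsilon,2U-\varepsilon]$, the ring is a Bose glass of density $1/2$ and compressibility $\kappa=2/(\pi W)$.
\end{theorem}

\emph{Proof.} Take $W_0=W$ and $\mu_0=W/2<U$. The only Fermi phases are $\pm1/4$, so $n=1/2$. Twice their difference is an integer, so Eq.~(\ref{sep}) follows from Eq.~(\ref{dio}). Lemma~\ref{tune} leaves $W$ unchanged. Equation~(\ref{BG}) was proved above for any tuned pair, and Eq.~(\ref{kappa}) gives the value of $\kappa$. $\square$

\section{Discussion}

We have obtained the deep-lattice part of the phase diagrams of Ref.~\cite{gordillo}, for $W<W_*$ at one particle per well and $W<2U$ at half a particle per well. The results hold for an irrational wavelength ratio and arbitrarily large rings, and they include all bands, transverse modes and occupations. The same proof gives a Bose glass at any other density whose Fermi phases satisfy Eq.~(\ref{sep}), within the range of Lemma~\ref{tune}.

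Compared with Refs.~\cite{m15,m22}, the particles are continuous bosons and their interaction is not treated as a perturbation. We also prove that the insulator is compressible, which is what distinguishes a glass from a gapped state. The glass at one particle per well contains empty, singly occupied and doubly occupied wells, so it has no counterpart in a single band of spinless fermions.

Theorem~\ref{one} shows that the edge of the Mott phase tends to $s_2E_{R_2}=U$ as the primary lattice deepens. It also restricts the superfluid that Ref.~\cite{gordillo} found above a narrow strip of Bose glass. In the incommensurate system, a superfluid can occupy only a vanishing fraction of the interval $(U,W_*)$ as $V\to\infty$.

We expect that the exceptional set in Theorem~\ref{one} cannot be removed. When two wells are resonant together, tunneling between them should open a narrow gap. Such gaps appear in simulations of bosons \cite{roux,roscilde,yao} and of the half-filled fermionic Hubbard chain \cite{goncalves}. We prove nothing about these values of $W$.

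The main limitation is that $V_0$ is not explicit, and that the limit $V\to\infty$ defining $U$ is taken at fixed $\omega_\perp$. We therefore do not claim that the theorems cover the depths $s_1\le16$ of Refs.~\cite{fallani,gordillo}. They also do not locate the superfluid boundary in shallow lattices, for which simulations remain the only quantitative guide.

\end{document}
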